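\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\ve}{\vec{e}}
\newcommand{\Ball}{\mathcal{B}}
\newcommand{\co}[1]{\langle #1\rangle}
\newcommand{\convp}{\xrightarrow{\,p\,}}

\title{Rerooting triangulations of growing genus:\\ the hyperbolic Brownian case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that uniform triangulations with $2n$ faces and genus $g$ converge locally to the hyperbolic Brownian plane of Budzinski (2018) when distances are divided by $(4n/15g)^{1/4}$. The convergence is quenched and holds for every sequence with $g\to\infty$ and $g=o(n)$. It follows from an approximation in total variation of balls of radius $O((n/g)^{1/4})$.
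\end{abstract}

\section{Introduction}

The geometry of random maps of size $n$ and genus $g$ is well understood at both ends of the range of $g$. In genus zero, triangulations converge locally to the uniform infinite planar triangulation (UIPT) \cite{AS}, whose scaling limit is the Brownian plane \cite{CLG1,B}. In fixed genus, rescaled quadrangulations converge to Brownian surfaces \cite{BM}. When $g$ is proportional to $n$, Budzinski and Louf \cite{BL} proved that the local limits of triangulations are the hyperbolic triangulations of Curien \cite{C}. See \cite{BCL,L2} for distances and \cite{L1} for boundaries in that regime.

In the range $1\ll g\ll n$, the theorem of \cite{BL} shows that balls of bounded radius converge to those of the UIPT, so they carry no trace of the genus. What is seen at the scale where the genus becomes visible has, to our knowledge, remained open for all such sequences $g$. (For maps with one face this range is studied in \cite{JL}.) The natural candidate is the hyperbolic Brownian plane, which Budzinski \cite{B} constructed as a scaling limit of infinite planar triangulations.

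We settle this problem, with no restriction on how slowly $g$ or $n/g$ grows. The main step is a concentration inequality for discs explored from many random roots, see Lemma~\ref{le:conc}. It has three applications:
\begin{enumerate}
\item Balls of radius $O((n/g)^{1/4})$ are close in total variation to those of the hyperbolic triangulation with parameter $e^{-5g/2n}/(12\sqrt3)$. See Theorem~\ref{te:balls}.
\item The rescaled triangulation converges in the quenched sense to the hyperbolic Brownian plane. See Theorem~\ref{te:main}.
\item Balls of radius $o((n/g)^{1/4})$ are close in total variation to those of the UIPT. See Theorem~\ref{te:uipt}.
\end{enumerate}

The method is taken from Stufler's work on conditioned multi-type Galton--Watson trees \cite[Sec.~3.1]{S}. There a tree is cut into pieces that would be independent without the conditioning. The conditioning has subexponential cost, so exponential concentration of piece counts survives it and gives a quenched limit. Our pieces are discs explored from $M$ random roots. Up to small errors, their joint law is at most a polynomial in $M$ times the law of independent pieces of a hyperbolic triangulation, and Hoeffding's inequality absorbs this factor. For this reason we need only upper bounds that are correct up to constants, and no asymptotic formula for the number of triangulations.

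Two other ingredients have predecessors in \cite{BL}: the use of the Goulden--Jackson recurrence to exclude non-planar events, and exploration from more than one root (the ``two holes argument''). Here both must work at a diverging scale.

\section*{Notation}

Throughout, $g=g_n\to\infty$ and $L:=n/g\to\infty$. Limits refer to $n\to\infty$, and inequalities involving $n$ are claimed for large $n$. The letters $c,C$ denote positive absolute constants that may change between occurrences. Subscripts indicate dependence on parameters. We set
\[
\lambda_c=\frac1{12\sqrt3},\qquad \varepsilon=\frac{5}{2L},\qquad \lambda_n=\lambda_c e^{-\varepsilon}.
\]
For power series in $x$, the relation $F\preceq G$ is coefficientwise, and we write
\[
\co{F}_k=\lambda_c^k\,[x^k]F,\qquad \Sigma_kF=\sum_{i\le k}\co{F}_i .
\]
For series with non-negative coefficients we often use
\begin{equation}\label{eq:elem}
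\co{FG}_k\le \max_i\co{F}_i\cdot\Sigma_kG,\qquad \Sigma_iF\cdot\Sigma_kG\le\Sigma_{i+k}(FG).
\end{equation}

\section*{Index of terminology}

\begin{tabular}{p{0.14\linewidth}p{0.78\linewidth}}
$\bT_n$ & Uniform triangulation with $2n$ faces and genus $g$, Section~\ref{sec:tri}.\\[2pt]
$W^\gamma_{q_1,\dots,q_b}$ & Series of triangulations with boundaries, Section~\ref{sec:tri}.\\[2pt]
$v,\ \omega$ & The integer $n+1-2g$ and the coefficient $\co{W_1^g}_v$, Section~\ref{sec:tri}.\\[2pt]
$U,R,h,y$ & Auxiliary algebraic series, Section~\ref{sec:series}.\\[2pt]
$\TT_\lambda,\ \mathcal P^h$ & Hyperbolic triangulation and hyperbolic Brownian plane, Section~\ref{sec:psht}.\\[2pt]
$H_q,\ \Gamma_q$ & Series of pieces and of histories with perimeter $q$, Section~\ref{sec:pieces}.\\[2pt]
$P_\gamma$ & Polynomial in $y$ that encodes genus $\gamma$, Section~\ref{sec:positive}.
\end{tabular}

\section{Basic definitions}

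\subsection{Triangulations}\label{sec:tri}

Surfaces are orientable, and loops and multiple edges are allowed. A triangulation is rooted at an oriented edge, whose starting point is the \emph{origin}. Let $\tau(n,g)$ count triangulations with $2n$ faces and genus $g$. They have $6n$ oriented edges and $n+2-2g$ vertices. Let $\bT_n$ be a uniform one. Its law is invariant under rerooting at a uniform oriented edge. The ball $\Ball_r(T,\ve)$ is the graph induced by the vertices within distance $r\ge1$ of the start of $\ve$, together with the root $\ve$ and the cyclic orders around its vertices.

A \emph{triangulation of the $(q_1,\dots,q_b)$-gon} has $b$ external faces of degrees $q_1,\dots,q_b$, and all its other faces are triangles. The external faces have simple, vertex-disjoint boundaries, each with a distinguished edge. Let $W^\gamma_{q_1,\dots,q_b}(x)$ count those of genus $\gamma$ by internal vertices. We write $w_q=W_q^0$. As usual, $w_2$ includes the map consisting of a single edge.

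To \emph{open} a triangulation at $\ve$, double this edge and draw a loop at its starting point inside the resulting $2$-gon. The loop bounds an external face. Opening preserves distances and is a bijection onto triangulations of the $1$-gon \cite[Sec.~1.2]{BL}. Hence, for $\gamma\ge1$,
\[
W_1^\gamma=\sum_{n'}\tau(n',\gamma)\,x^{n'+1-2\gamma}.
\]
We put $v=n+1-2g$ and $\omega=\co{W_1^g}_v=\lambda_c^v\tau(n,g)$. Undoing the opening at one boundary at a time gives, for $b$ boundaries of length $1$,
\begin{equation}\label{eq:loops}
[x^{n'+2-2\gamma-b}]\,W^\gamma_{1,\dots,1}\le(6n'+4b)^{b-1}\tau(n',\gamma).
\end{equation}

\subsection{Auxiliary series}\label{sec:series}

Write $z=x/\lambda_c$, and let $U$ be the power series with $U=z(3-2U)^{-1/2}$. It is the generating function of the size of a critical aperiodic Galton--Watson tree. The series
\[
R=(1-2U/3)^{-1/2},\qquad h=\frac{U}{4(3-2U)},\qquad y=\frac{U}{3(1-U)}
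\]
have non-negative coefficients. They satisfy $R^2=1+8h$, $h=xR^3$ and $U=12xR$. Also $R(0)=1$ and $R(\lambda_c)=\sqrt3$.

By standard singularity analysis \cite[Thm.~VI.6]{FS}, $U$ is continuous for $|z|\le1$, with $|U|<1$ unless $z=1$. In a $\Delta$-domain at $z=1$ it satisfies
\begin{equation}\label{eq:U}
1-U=\sqrt{2(1-z)/3}+O(|1-z|).
\end{equation}
Thus $y\sim(6(1-z))^{-1/2}$ and $\co{y}_k\sim(6\pi k)^{-1/2}$. In particular $\Sigma_Ly\ge c\sqrt L$, and \eqref{eq:elem} gives
\begin{equation}\label{eq:ymult}
\Sigma_kF\le CL^{-1/2}\,\Sigma_{k+L}(yF)\qquad\text{whenever }F\succeq0 .
\end{equation}

\subsection{Hyperbolic limits and quenched convergence}\label{sec:psht}

For $0<\lambda\le\lambda_c$, the \emph{planar stochastic hyperbolic triangulation} $\TT_\lambda$ is a random one-ended triangulation of the plane \cite{C,B}; see \cite[Sec.~1.3]{BL}. If $\st$ is a finite rooted planar triangulation with $k+1$ vertices and one simple hole of perimeter $q$, then
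\begin{equation}\label{eq:psht}
\Prob(\st\subset\TT_\lambda)=\kappa_q(\lambda)\lambda^k,\qquad
\kappa_q=(12/U)^{q-1}s_q(h),\qquad s_q(h)=\sum_{i=0}^{q-1}\binom{2i}{i}h^i .
\end{equation}
Here $U$ and $h$ are evaluated at $x=\lambda$. The case $\lambda=\lambda_c$ is the UIPT.

Write $a^{-1}T$ for the vertex set of $T$ with the graph distance divided by $a$, pointed at the origin. We use the following result.

\begin{proposition}[Budzinski {\cite[Thm.~1]{B}}]\label{pro:bud}
Suppose that $a\to\infty$ and $\lambda=\lambda_c\bigl(1-\tfrac23a^{-4}+o(a^{-4})\bigr)$. Then $a^{-1}\TT_\lambda$ converges in distribution, in the local Gromov--Hausdorff topology, to the hyperbolic Brownian plane $\mathcal P^h$.
\end{proposition}

We say that $a_n^{-1}\bT_n$ converges in the \emph{quenched} sense if the random measure
\[
\frac1{6n}\sum_{\ve}\delta_{a_n^{-1}(\bT_n,\ve)}
\]
converges in probability to a deterministic law. By rerooting invariance, this implies convergence in distribution.

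\subsection{Pieces}\label{sec:pieces}

We explore an opened triangulation of positive genus, or the opened $\TT_\lambda$, by peeling. The explored part is a disc with a simple boundary, whose length $q$ is the \emph{perimeter}. Initially it is the external face, and $q=1$.

At each step we choose a boundary edge incident to a boundary vertex nearest to the origin, breaking ties by a fixed rule. The nearest boundary vertices are determined by the explored part. We reveal the triangle behind this edge.
\begin{enumerate}
\item If its third vertex is not on the boundary, the perimeter becomes $q+1$.
\item Otherwise, removing the triangle and splitting that vertex leaves two boundaries of total length $q+1$. If one of them bounds a finite planar triangulation of the $(i+1)$-gon, we add it to the explored part. The perimeter becomes $q-i$, where $0\le i\le q-1$.
\item In the remaining case the exploration \emph{fails}.
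\end{enumerate}

A \emph{history} $\st$ is a finite sequence of steps of the first two kinds, including the side and the filling in each step of the second kind. We identify it with the explored part, and let $k(\st)$ count its vertices other than the origin. A \emph{piece of perimeter $q$} is a history that reaches perimeter $q$ for the first time at its end. Let $H_q$ and $\Gamma_q$ be the sums of $x^{k(\st)}$ over pieces and over all histories of final perimeter $q$, respectively.

Gluing a piece to a boundary is injective, because the exploration recovers the piece. Hence
\begin{equation}\label{eq:glue}
H_q\,W^\gamma_{q,q_2,\dots,q_b}\preceq W^\gamma_{1,q_2,\dots,q_b}\qquad(\gamma\ge1).
\end{equation}

In $\TT_\lambda$ the exploration never fails and the perimeter tends to infinity \cite{C,CLG2,BL}. A history of final perimeter $q$ occurs with probability $\kappa_q(\lambda)\lambda^{k(\st)}$. Therefore
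\begin{equation}\label{eq:H}
H_q(\lambda)=1/\kappa_q(\lambda),
\end{equation}
and the piece of perimeter $q$ in $\TT_\lambda$ equals $\st$ with probability $\lambda^{k(\st)}/H_q(\lambda)$.

Finally, the weights
\[
\mu(1)=12\lambda_c=1/\sqrt3,\qquad \mu(-i)=2\cdot12^{-i}w_{i+1}(\lambda_c)\quad(i\ge0)
\]
form a centred probability distribution with $\mu(-i)=O(i^{-5/2})$, see \cite[Sec.~6.1]{CLG2}. Let $(X_i)_{i\ge0}$ be the random walk from $0$ with steps $\mu$. At $x=\lambda_c$, the total weight of the step sequences along a given perimeter path from $q$ to $q'$ is $12^{q-q'}$ times the probability that the walk has these increments.

\section{The cost of fixing the size}

\subsection{A positive expansion}\label{sec:positive}

Put $D=x\,\mathrm d/\mathrm dx$. For $\gamma\ge1$ let
\[
G_\gamma=x^{2\gamma}W_1^\gamma=\sum_{n'}\tau(n',\gamma)x^{n'+1},\qquad \Phi_\gamma=(3D-1)G_\gamma .
\]
The Goulden--Jackson recurrence \cite{GJ}, in the form given in \cite[Sec.~1.2]{BL}, states that
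\begin{equation}\label{eq:GJ}
DG_\gamma=4x^2(D+1)(3D+1)\Phi_{\gamma-1}+4x\sum_{i=0}^{\gamma}\Phi_i\Phi_{\gamma-i}.
\end{equation}
Here $\Phi_0=\frac12+2x+\sum_{n'\ge1}(3n'+2)\tau(n',0)x^{n'+1}$, which equals $R/2$ by the classical planar enumeration.

The algebraic form of $G_\gamma$ is classical \cite{G}, and a recurrence of this kind is integrated in \cite{CC}. What we need is positivity. Put
\[
\delta=y(1+y)\,\mathrm d/\mathrm dy,\qquad P_\gamma=RG_\gamma,\qquad Q_\gamma=(3\delta-1)P_\gamma .
\]

\begin{lemma}\label{le:poly}
For $\gamma\ge1$, the series $P_\gamma$ is a polynomial in $y$ with non-negative coefficients, and all its exponents lie between $2\gamma$ and $5\gamma-3$. The sum of its coefficients is at most $C^\gamma(\gamma!)^2$, and the coefficient of $y^{5\gamma-3}$ is at least $c^\gamma(\gamma!)^2$. Moreover $\Phi_\gamma=R(1+y)Q_\gamma$, and
\begin{equation}\label{eq:Pineq}
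Q_\gamma\succeq6\gamma\,yP_\gamma,\qquad
P_\gamma\succeq\frac{\gamma^2}3\,y^5P_{\gamma-1}\quad(\gamma\ge2),\qquad
y^3\sum_{i=1}^{\gamma-1}i(\gamma-i)P_iP_{\gamma-i}\preceq\gamma P_\gamma .
\end{equation}
These inequalities hold coefficientwise in $y$, and hence in $x$.
\end{lemma}

\begin{proof}
Write $Y=1+y$. The definitions give
\[
D=(1+3y)\delta,\qquad 1+3y=R^2Y=\frac1{1-U},\qquad DR=yR,\qquad 4hY=y .
\]
Hence, for any series $f$,
\begin{align*}
(3D-1)(R^{-1}f)&=RY(3\delta-1)f,\\
(3D+1)(Rf)&=R^3Y(3\delta+1)f,\\
(D+1)(R^3f)&=R^5Y(\delta+1)f .
\end{align*}
The first identity yields $\Phi_\gamma=RYQ_\gamma$.

The terms $i=0$ and $i=\gamma$ in \eqref{eq:GJ} add up to $(U/3)\Phi_\gamma$. Moving them to the left turns that side into $\delta G_\gamma+(U/3)G_\gamma=R^{-1}\delta P_\gamma$. With the convention $YQ_0=1/2$ we obtain
\[
\delta P_\gamma=4h^2\,Y(\delta+1)\,Y(3\delta+1)(YQ_{\gamma-1})+4hY^2\sum_{i=1}^{\gamma-1}Q_iQ_{\gamma-i}.
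\]
For $\gamma=1$ this gives $P_1=y^2/16$. For $\gamma\ge2$, the identity $\delta Y=yY$ gives
\begin{equation}\label{eq:Prec}
\frac{\mathrm dP_\gamma}{\mathrm dy}=\frac y4\,(\delta+2y+1)(3\delta+3y+1)Q_{\gamma-1}+\sum_{i=1}^{\gamma-1}Q_iQ_{\gamma-i}.
\end{equation}
Since $\delta y^j=jy^j+jy^{j+1}$ and $P_\gamma$ has no constant term, positivity and the range of exponents follow by induction. The first inequality in \eqref{eq:Pineq} follows too.

Next, $y\,\mathrm dP_\gamma/\mathrm dy\preceq5\gamma P_\gamma$. In \eqref{eq:Prec}, the first term dominates $\frac94\gamma^3y^4P_{\gamma-1}$, and the sum dominates $36y^2\sum_i i(\gamma-i)P_iP_{\gamma-i}$. This proves the other two inequalities. The second one gives the bound on the leading coefficient.

Let $\alpha_\gamma(\gamma!)^2$ be the sum of the coefficients of $P_\gamma$. Evaluating \eqref{eq:Prec} at $y=1$ gives
\[
\alpha_\gamma\le C\alpha_{\gamma-1}+C\sum_{i=1}^{\gamma-1}\alpha_i\alpha_{\gamma-i}.
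\]
Comparison with the corresponding quadratic equation shows that $\alpha_\gamma\le C^\gamma$.
\end{proof}

\subsection{Sums of independent sizes}

For $0<z<1$, let $\xi$ have the law $\Prob(\xi=k)=\co{y}_kz^k/y(\lambda_cz)$. Let $S_j$ be a sum of $j$ independent copies of $\xi$.

\begin{lemma}\label{le:llt}
As $z\uparrow1$ and $j\to\infty$, at any relative speed, $\Ex S_j\sim j/(2(1-z))$ and
\[
\max_k\Prob(S_j=k)\le C(1-z)/\sqrt j .
\]
If $\Ex S_j$ is an integer, then also $\Prob(S_j=\Ex S_j)\ge c(1-z)/\sqrt j$.
\end{lemma}

\begin{proof}
Since $\co{y}_k\sim(6\pi k)^{-1/2}$, the variable $(1-z)\xi$ converges with all its moments to a Gamma law of shape $1/2$. Let $\varphi$ be its characteristic function.

There are constants $0<u_0<u_1$ with the following properties. For $|u|\le u_0$ we have $|\varphi(u)|\le e^{-cu^2}$, by the convergence of moments. For $u_0\le|u|\le u_1$ we have $|\varphi(u)|\le1-c$, by locally uniform convergence to $(1-\mathrm iu)^{-1/2}$. For $u_1\le|u|\le\pi/(1-z)$ we have $|\varphi(u)|\le C|u|^{-1/2}\le|u|^{-1/3}$, because $|y(\lambda_c\zeta)|\le C|1-\zeta|^{-1/2}$ for $|\zeta|<1$.

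These bounds allow dominated convergence in the Fourier inversion formula. So $S_j$ satisfies the Gaussian local limit theorem, with variance asymptotic to $j/(2(1-z)^2)$.
\end{proof}

\subsection{Coefficient bounds}

The following series will control failures of the exploration:
\[
E=W^{g-1}_{1,1}+\sum_{i=1}^{g-1}W_1^{i}W_1^{g-i}.
\]

\begin{proposition}\label{pro:cost}
There is an absolute constant $C_0$ such that, for each fixed $B>0$ and all large $n$,
\begin{align}
\co{W_1^g}_{v-k}&\le C_0\,e^{-\varepsilon k}\,\omega &&\text{for integers }|k|\le BL,\label{eq:ca}\\
\Sigma_{v-k}W_1^g&\le C_B\,L\,e^{-k/2L}\,\omega &&\text{for }k\ge-BL,\label{eq:cb}\\
\Sigma_{v+BL}E&=o(L^{-1/2}\omega).\label{eq:cc}
\end{align}
\end{proposition}

\begin{proof}
Put $m=n+1$ and $J=5g-1$, so that $\co{G_g}_m=\lambda_c^{2g}\omega$. By Lemma~\ref{le:poly},
\[
\Phi_g=R\sum_{j=2g}^{J}b_jy^j,\qquad b_j\ge0,\qquad \sum_jb_j\le C^gb_J .
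\]
For each $j$ choose $z_j$ with $\Ex S_j=m$. Uniformly in $j$ we have $z_j=\exp(-(1+o(1))j/2n)$.

The series $R$ satisfies $R\succeq1$ and $R(\lambda_c)=\sqrt3$. By Lemma~\ref{le:llt}, for every integer $k$,
\[
\co{Ry^j}_{m-k}\,z_j^{m-k}\le\sqrt3\;y(\lambda_cz_j)^j\max_i\Prob(S_j=i)\le C\co{Ry^j}_m\,z_j^m .
\]
Summing over $j$ gives
\begin{equation}\label{eq:mix}
\co{\Phi_g}_{m-k}\le C\co{\Phi_g}_m\sum_j\rho_jz_j^k,\qquad\text{where }\rho_j=\frac{b_j\co{Ry^j}_m}{\co{\Phi_g}_m}.
\end{equation}

The probability vector $(\rho_j)$ concentrates on $j=5g-o(g)$. To see this, apply Lemma~\ref{le:llt} with $z=z_J$ to both $S_j$ and $S_J$. This gives $\co{Ry^j}_m\le Cy(\lambda_cz_J)^{j-J}\co{Ry^J}_m$. As $y(\lambda_cz_J)\to\infty$, for every $\eta>0$ we get
\[
\sum_{j\le J-\eta g}\rho_j\le C^g\,y(\lambda_cz_J)^{-\eta g}\to0 .
\]
Consequently the sum in \eqref{eq:mix} is at most $2e^{-\varepsilon k}$ for $|k|\le BL$. Since $\co{\Phi_g}_i=(3i-1)\co{G_g}_i$ and $L=o(n)$, this proves \eqref{eq:ca}.

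We have $e^{-3/L}\le z_j\le e^{-1/2L}$ for all $j$. So \eqref{eq:mix} also yields
\[
\Sigma_{m-k}\Phi_g\le C_BLe^{-k/2L}\co{\Phi_g}_m\qquad(k\ge-BL).
\]
By \eqref{eq:Pineq}, $\Phi_g\succeq6gy^2P_g$. Using \eqref{eq:ymult} twice, together with $gL=n$, we obtain
\begin{equation}\label{eq:Psum}
\Sigma_{m-k}P_g\le\frac Cn\,\Sigma_{m-k+2L}\Phi_g\le C_BLe^{-k/2L}\co{G_g}_m\qquad(k\ge-BL).
\end{equation}
As $G_\gamma\preceq P_\gamma$ for all $\gamma\ge1$, this proves \eqref{eq:cb}.

For \eqref{eq:cc}, write $m'=m+BL$. By \eqref{eq:loops},
\[
\Sigma_{m'}(x^{2g}E)\le Cn\,\Sigma_{m'}P_{g-1}+\sum_{i=1}^{g-1}\Sigma_{m'}(P_iP_{g-i}).
\]
We bound these terms by $L^{-1/2}\co{G_g}_m$ times a small factor. In each case we use \eqref{eq:ymult} to insert powers of $y$, then \eqref{eq:Pineq}, and then \eqref{eq:Psum}. Fix an integer $b\ge2$.
\begin{itemize}
\item In the first term we insert $y^5$. The resulting factor is $C_Bng^{-2}L^{-1}=C_B/g$.
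\item For $b\le i\le g-b$ we have $i(g-i)\ge bg/2$. After inserting $y^3$, these terms together give the factor $C_B/b$.
\item For $i<b$, the polynomial $P_i$ is fixed and has degree $5i-3$, while $y^{5i}P_{g-i}\preceq C_bg^{-2}P_g$. We complete each monomial of $P_i$ to $y^{5i}$, which inserts at least three powers of $y$. The factor is $C_{B,b}/g^2$. The case $i>g-b$ is symmetric.
\end{itemize}
Letting $n\to\infty$ and then $b\to\infty$ proves \eqref{eq:cc}.
\end{proof}

\section{Rerooted triangulations}

In this section we fix an integer $A\ge1$ and put $p=A\lceil\sqrt L\rceil$. Let $\hat\st$ be the piece of perimeter $p$ in $\TT_{\lambda_n}$. For an oriented edge $\ve$ of $\bT_n$, let $\st(\ve)$ be the piece of perimeter $p$ explored from $\ve$. It exists unless the exploration fails first.

\subsection{Pieces of hyperbolic triangulations}

\begin{lemma}\label{le:pieces}
There is an absolute constant $K$ such that, for all $q\ge1$,
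\begin{gather}
H_q(\lambda_c)\asymp12^{-q}q^{-1/2},\qquad \Sigma_{Kq^2}H_q\ge\tfrac12H_q(\lambda_c),\qquad \max_k\co{H_q}_k\le Cq^{-2}H_q(\lambda_c),\label{eq:Hb}\\
\Gamma_q(\lambda_c)\le C12^{-q},\qquad\max_k\co{\Gamma_q}_k\le Cq^{-2}12^{-q}.\label{eq:Gb}
\end{gather}
Furthermore,
\begin{equation}\label{eq:hat}
\Ex\,k(\hat\st)\le C_AL,\qquad\max_i\Prob(k(\hat\st)=i)\le C_A/L .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:H}, the identity $H_q\,s_q(h)=(U/12)^{q-1}$ holds on the closed disc $|z|\le1$. Since $s_q(1/4)\asymp\sqrt q$, the first estimate follows.

For $0<\lambda\le\lambda_c$, monotonicity of $s_q$ gives
\begin{equation}\label{eq:laplace}
H_q(\lambda)/H_q(\lambda_c)\ge U(\lambda)^{q-1}.
\end{equation}
At $\lambda=\lambda_c(1-c/q^2)$, with $c$ small, the right side is at least $3/4$ by \eqref{eq:U}. For large $K$, the coefficients of index above $Kq^2$ contribute at most $1/4$ to the left side. This gives the second estimate.

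Now take $z=e^{\mathrm i\vartheta}$ with $0<|\vartheta|\le\pi$, and put $u=q|\vartheta|^{1/2}$. By \eqref{eq:U},
\[
|4h|\le|U|\le1-c|\vartheta|^{1/2},\qquad|1-4h|\le C|\vartheta|^{1/2}.
\]
Since $\binom{2i}i\le4^i/\sqrt i$, we have
\[
\bigl|s_q(h)-(1-4h)^{-1/2}\bigr|\le\frac{|U|^q}{\sqrt q\,(1-|U|)}\le C|\vartheta|^{-1/4}u^{-1/2}.
\]
Once $u$ exceeds a large constant, it follows that $|s_q(h)|\ge c|\vartheta|^{-1/4}$, and hence
\[
|H_q(\lambda_cz)|/H_q(\lambda_c)\le C\sqrt u\,e^{-cu}.
\]
For smaller $u$ this ratio is at most $1$. Its integral over $\vartheta$ is therefore $O(q^{-2})$, and Fourier inversion completes the proof of \eqref{eq:Hb}.

Reversing the order of the increments of the walk gives
\[
12^{q-1}\Gamma_q(\lambda_c)=\sum_{k\ge0}\Prob\Bigl(X_k=q-1,\ \min_{i\le k}X_i\ge0\Bigr)=\sum_{k\ge0}\Prob\Bigl(X_k=q-1=\max_{i\le k}X_i\Bigr).
\]
Each time counted in the last sum is followed with probability $\mu(1)$ by an upward step, after which no such time occurs again. So the sum is at most $\sqrt3$. Cutting a history at its first visit to $q$ writes $\Gamma_q$ as $H_q$ times a series with non-negative coefficients. Thus \eqref{eq:Gb} follows from \eqref{eq:Hb}.

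Finally, $s_p(h)$ is increasing in $x$, so
\[
\Ex\,k(\hat\st)=\frac{DH_p}{H_p}(\lambda_n)\le p\,\frac{DU}{U}(\lambda_n)\le Cp\sqrt L .
\]
By \eqref{eq:laplace}, $H_p(\lambda_n)\ge c_AH_p(\lambda_c)$. Together with \eqref{eq:Hb}, this gives the last bound.
\end{proof}

By \eqref{eq:elem} and \eqref{eq:Hb}, for any series $F\succeq0$,
\begin{equation}\label{eq:unglue}
H_qF\preceq G\quad\Longrightarrow\quad\Sigma_jF\le C\,12^q\sqrt q\;\Sigma_{j+Kq^2}G .
\end{equation}

\subsection{Planarity and disjointness}

\begin{lemma}\label{le:planar}
Let $\ve$ and $\ve\,'$ be independent uniform oriented edges of $\bT_n$.
\begin{enumerate}
\item With probability tending to $1$, the piece $\st(\ve)$ exists.
\item For all $B>0$, the probability that it exists and $k(\st(\ve))>BL$ is at most $C_Ae^{-B/2}$.
\item With probability tending to $1$, the pieces $\st(\ve)$ and $\st(\ve\,')$ share no vertex of $\bT_n$.
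\end{enumerate}
\end{lemma}

\begin{proof}
We may take $\ve$ to be the root.

\emph{Part 1.} The triangulation is finite, so an exploration that never reaches $p$ fails at some perimeter $q<p$. After the failing triangle is removed, there are two possibilities. The rest is connected, with two boundaries and genus $g-1$, or it has two components of positive genus. These remainders are counted by
\[
E_q=\sum_{q_1+q_2=q+1}\Bigl(W^{g-1}_{q_1,q_2}+\sum_{i=1}^{g-1}W^i_{q_1}W^{g-i}_{q_2}\Bigr).
\]
By \eqref{eq:glue}, each bracket multiplied by $H_{q_1}H_{q_2}$ is dominated by $E$. Two applications of \eqref{eq:unglue} give
\[
\Sigma_vE_q\le Cq^2\,12^q\,\Sigma_{v+2Kp^2}E .
\]
By \eqref{eq:elem}, \eqref{eq:Gb} and \eqref{eq:cc}, the probability of failure is at most
\[
\frac1\omega\sum_{q<p}\co{\Gamma_qE_q}_v\le\frac{Cp}\omega\,\Sigma_{v+2Kp^2}E=o(pL^{-1/2})=o(1).
\]

\emph{Part 2.} By \eqref{eq:Hb}, \eqref{eq:glue}, \eqref{eq:unglue} and \eqref{eq:cb}, the probability in question is
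\[
\frac1\omega\sum_{k>BL}\co{H_p}_k\co{W_p^g}_{v-k}\le\frac{C}{p^2\omega}\,\Sigma_{v-BL+Kp^2}W_1^g\le C_Ae^{-B/2}.
\]

\emph{Part 3.} A piece $\st$ has at most $3(k(\st)+1)$ edges, and $L=o(n)$. So by Parts 1 and 2, with probability tending to $1$, both pieces exist and neither contains the root edge of the other.

Suppose that this holds and that the pieces share a vertex. Consider the first time at which the exploration from $\ve\,'$ meets a vertex of $\st(\ve)$. This cannot happen by filling a disc, since the disc would then contain the connected set $\st(\ve)$ and hence $\ve$. Two cases remain. In each, one of the $p$ boundary vertices of $\st(\ve)$ is singled out.
\begin{itemize}
\item The edge $\ve\,'$ starts at that vertex. Remove $\st(\ve)$, open the rest at $\ve\,'$, and split the vertex shared by the two external faces. This leaves a triangulation of the $(p+1)$-gon of genus $g$.
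\item After a history of perimeter $q<p$, a revealed triangle has that vertex as its third vertex. Remove both explored parts and the triangle, and split the vertex. This leaves a triangulation of the $(p+q+1)$-gon of genus $g$.
\end{itemize}
Both operations can be undone given the explored parts and the chosen vertex. So the probability of the two cases is at most
\[
\frac{Cp}{n\omega}\Bigl(\co{H_pW^g_{p+1}}_v+\sum_{q<p}\co{H_p\Gamma_qW^g_{p+q+1}}_{v-1}\Bigr).
\]
For $0\le q<p$, we have $\Sigma_vW^g_{p+q+1}\le C_A12^{p+q}\sqrt p\,L\omega$ by \eqref{eq:unglue} and \eqref{eq:cb}. By \eqref{eq:Hb} and \eqref{eq:Gb}, each of the $p$ terms in the bracket is therefore at most $C_Ap^{-2}L\omega$. The total is at most $C_AL/n=C_A/g\to0$.
\end{proof}

\subsection{Concentration of piece counts}

Let $F=F_n$ be any function from the pieces of perimeter $p$ to $[0,1]$. We set $F(\st(\ve))=0$ if the piece does not exist.

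\begin{lemma}\label{le:conc}
Fix $\eta>0$ and $M\ge1$, and let $\ve_1,\dots,\ve_M$ be independent uniform oriented edges of $\bT_n$. Then
\begin{equation}\label{eq:conc}
\limsup_{n\to\infty}\Prob\Bigl(\Bigl|\frac1M\sum_{i=1}^MF(\st(\ve_i))-\Ex F(\hat\st)\Bigr|>\eta\Bigr)\le C_AM^2\bigl(e^{-2\eta^2M}+e^{-M/2}\bigr).
\end{equation}
Consequently,
\begin{equation}\label{eq:quench}
\frac1{6n}\sum_{\ve}F(\st(\ve))-\Ex F(\hat\st)\convp0 .
\end{equation}
\end{lemma}

\begin{proof}
Write $\lambda=\lambda_n$, and let $\ve_0$ be the root of $\bT_n$. By Lemma~\ref{le:planar}, we may assume that the pieces $\st(\ve_0),\dots,\st(\ve_M)$ exist, are vertex-disjoint, and each have $k\le ML$. The probability of the complementary event is at most $C_AMe^{-M/2}+o(1)$.

\emph{Comparison with independent pieces.} Let $\hat\st_0,\dots,\hat\st_M$ be independent copies of $\hat\st$, and let $\nu$ be the law of $\sum_{i=0}^Mk(\hat\st_i)$. Define
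\[
Z(j)=\frac{H_p(\lambda)^{M+1}\,\lambda^{j+M}\,[x^j]W^g_{p,\dots,p}}{(6n)^M\,\lambda^v\,\tau(n,g)},
\]
where the series has $M+1$ boundaries.

Take pieces $\st_0,\dots,\st_M$ with $\sum_ik(\st_i)=k$. Removing disjoint copies of them from $\bT_n$ leaves a triangulation of the $(p,\dots,p)$-gon with $v-M-k$ internal vertices. Together with the pieces, it determines $(\bT_n,\ve_1,\dots,\ve_M)$. Hence
\begin{equation}\label{eq:dom}
\Prob\bigl(\st(\ve_i)=\st_i\text{ for all }i,\text{ disjoint}\bigr)\le Z(v-M-k)\;\Prob\bigl(\hat\st_i=\st_i\text{ for all }i\bigr).
\end{equation}
So $Z$ plays the role of the conditioning in \cite{S}.

\emph{The conditioning is cheap.} Let $B$ be fixed and $|j-v|\le BL$. By \eqref{eq:glue}, \eqref{eq:loops} and \eqref{eq:ca},
\[
\sum_k\nu(k)Z(j-k)\le\frac{\lambda^{j+M}[x^j]W^g_{1,\dots,1}}{(6n)^M\lambda^v\tau(n,g)}
\le(1+o(1))\,\frac{\lambda^{j+M}[x^{j+M}]W_1^g}{\lambda^v\tau(n,g)}\le2C_0 .
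\]
By \eqref{eq:hat} and Markov's inequality, $\nu$ gives mass at least $1/2$ to an interval $[0,C_AML]$. Now sum the last display over all $j$ between $v-M-(M+1)ML$ and $v+C_AML$. This yields
\begin{equation}\label{eq:cheap}
\sum_{0\le k\le(M+1)ML}Z(v-M-k)\le C_AM^2L .
\end{equation}

\emph{Concentration.} Let $\mathcal E$ be the event that $M^{-1}\sum_{i=1}^MF(\hat\st_i)$ differs from its mean by more than $\eta$. By Hoeffding's inequality, $\Prob(\mathcal E)\le2e^{-2\eta^2M}$. The piece $\hat\st_0$ is independent of the others, so \eqref{eq:hat} gives
\[
\Prob\Bigl(\mathcal E,\ \sum_{i=0}^Mk(\hat\st_i)=k\Bigr)\le\frac{C_A}{L}\,e^{-2\eta^2M}\qquad\text{for all }k .
\]
Combining this with \eqref{eq:dom} and \eqref{eq:cheap} proves \eqref{eq:conc}.

Given $\bT_n$, the variables $F(\st(\ve_i))$ are independent, and their mean is the average in \eqref{eq:quench}. Their empirical mean is within $\eta$ of that average, except with probability $2e^{-2\eta^2M}$. Letting $M\to\infty$ in \eqref{eq:conc} therefore gives \eqref{eq:quench}.
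\end{proof}

\section{Applications}

\subsection{Balls at the hyperbolic scale}

We first check that pieces contain the balls of interest.

\begin{lemma}\label{le:cover}
For all $r,\eta>0$ there is an integer $A$ such that the following holds for all large $L$ and all $\lambda\in[\lambda_ce^{-3/L},\lambda_c]$. With probability at least $1-\eta$, the boundary of the piece of perimeter $A\lceil\sqrt L\rceil$ in $\TT_\lambda$ is at distance more than $rL^{1/4}$ from the origin.
\end{lemma}

\begin{proof}
Run the exploration forever. The terms of the sum $s_q(h)$ are non-increasing, and $U(\lambda)\ge e^{-C/\sqrt L}$. So for some absolute constant $C_1$,
\[
\kappa_{2q}/\kappa_q\le2\cdot12^qe^{C_1q/\sqrt L},\qquad\text{and}\qquad\kappa_{q-1}/\kappa_q\ge c\quad(q\ge2).
\]

\emph{Doubling the perimeter takes time.} A continuation from perimeter $q$ to perimeter $2q$ has conditional probability equal to its weight at $\lambda$ times $\kappa_{2q}/\kappa_q$. Weights increase with $\lambda$. Also $\Ex e^{\vartheta X_1}\le\exp(C_2\vartheta^{3/2})$ for $0\le\vartheta\le1$, because $\mu$ is centred, is supported on $(-\infty,1]$, and has $\mu(-i)=O(i^{-5/2})$. Hence the probability of going from $q$ to $2q$ within $N$ steps is at most
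\[
2e^{C_1q/\sqrt L}\;\Prob\Bigl(\max_{i\le N}X_i\ge q\Bigr)\le2\exp\bigl(C_1q/\sqrt L-\vartheta q+C_2N\vartheta^{3/2}\bigr).
\]
Take $\vartheta=(C_1+2)/\sqrt L$ and $N=\lfloor aqL^{1/4}\rfloor$, with $a>0$ a small absolute constant. The bound is then at most $2e^{-q/\sqrt L}$.

\emph{Meanwhile the radius grows.} Let $d$ be the distance from the origin to the boundary. New boundary vertices are at distance at least $d+1$. So $d$ never decreases, and the number of boundary vertices at distance $d$ does not increase while $d$ stays constant.

Call a step \emph{good} if it removes such a vertex from the boundary. At perimeter $q'\ge2$, one way to do so is to swallow the other boundary edge at the chosen vertex. So a step is good with probability at least $\kappa_{q'-1}/\kappa_{q'}\ge c$. At perimeter $1$, the next step goes up with probability at least $c$. Thus any two consecutive steps contain a good one with conditional probability at least $c$. It follows that $N$ steps contain at least $cN$ good ones, except with probability $e^{-cN}$. While the perimeter is below $2q$, any $2q$ good steps increase $d$.

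Between the first visits to $q$ and to $2q$, the distance $d$ therefore increases by at least $cL^{1/4}-1$, except with probability $2e^{-q/\sqrt L}+e^{-cN}$. Apply this with $q=2^i\lceil\sqrt L\rceil$ for $I\le i<2I$, and take $A=2^{2I}$ with $I$ large.
\end{proof}

\begin{theorem}\label{te:balls}
Suppose that $g\to\infty$, $g=o(n)$, and $1\le r_n=O((n/g)^{1/4})$. Let $\lambda_n=\lambda_ce^{-5g/2n}$. For every sequence of functions $f_n$ with values in $[0,1]$,
\begin{equation}\label{eq:balls}
\frac1{6n}\sum_{\ve}f_n\bigl(\Ball_{r_n}(\bT_n,\ve)\bigr)-\Ex f_n\bigl(\Ball_{r_n}(\TT_{\lambda_n})\bigr)\convp0 .
\end{equation}
In particular,
\[
d_{\mathrm{TV}}\bigl(\Ball_{r_n}(\bT_n),\Ball_{r_n}(\TT_{\lambda_n})\bigr)\to0 .
\]
\end{theorem}

\begin{proof}
Say that a piece \emph{covers} if its boundary is at distance more than $r_n$ from the origin. Such a piece determines the ball of radius $r_n$. Given $\eta>0$, use Lemma~\ref{le:cover} to choose $A$ so that $\hat\st$ covers with probability at least $1-\eta$.

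Apply \eqref{eq:quench} to the indicator of covering. With probability tending to $1$, all but a proportion $2\eta$ of the oriented edges of $\bT_n$ have a covering piece. Apply \eqref{eq:quench} again, to the function that equals $f_n$ of the ball on covering pieces and $0$ otherwise. It follows that the difference in \eqref{eq:balls} has absolute value at most $4\eta$ with probability tending to $1$. This proves \eqref{eq:balls}.

For the last claim, let $f_n$ be the indicator of a set that attains the total variation distance, and take expectations.
\end{proof}

\subsection{The hyperbolic Brownian plane}

\begin{theorem}\label{te:main}
Suppose that $g\to\infty$ and $g=o(n)$. Then
\[
\Bigl(\frac{15g}{4n}\Bigr)^{1/4}\bT_n\longrightarrow\mathcal P^h
\]
in the local Gromov--Hausdorff topology, both in distribution and in the quenched sense.
\end{theorem}

\begin{proof}
Let $a_n=(4n/15g)^{1/4}$. Then $\varepsilon=\frac23a_n^{-4}$, so Proposition~\ref{pro:bud} shows that $a_n^{-1}\TT_{\lambda_n}$ converges in distribution to $\mathcal P^h$.

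Let $f$ be bounded and Lipschitz for the local Gromov--Hausdorff distance. For large $r$, it is uniformly close to a function of the metric ball of radius $r$. In a rescaled triangulation, this ball and its metric are determined by $\Ball_{2ra_n}$. Theorem~\ref{te:balls} therefore gives
\[
\frac1{6n}\sum_{\ve}f\bigl(a_n^{-1}(\bT_n,\ve)\bigr)\convp\Ex f(\mathcal P^h).
\]
The underlying space is separable, so this is quenched convergence.
\end{proof}

\subsection{Below the hyperbolic scale}

\begin{theorem}\label{te:uipt}
If $r_n=o((n/g)^{1/4})$, then Theorem~\ref{te:balls} holds with the UIPT in place of $\TT_{\lambda_n}$.
\end{theorem}

\begin{proof}
Choose $L'\to\infty$ with $r_n^4\le L'=o(L)$. Given $\eta>0$, apply Lemma~\ref{le:cover} with $L'$ and $\lambda_c$. This gives $p'=O(\sqrt{L'})$ such that the piece of perimeter $p'$ in the UIPT determines $\Ball_{r_n}$ with probability at least $1-\eta$.

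The probability of a piece $\st$ under $\lambda_n$ is at least $e^{-\varepsilon k(\st)}$ times its probability under $\lambda_c$. By \eqref{eq:laplace}, the total variation distance between the two laws of the piece is at most
\[
1-\frac{H_{p'}(\lambda_n)}{H_{p'}(\lambda_c)}\le1-U(\lambda_n)^{p'}=O\bigl(\sqrt{L'/L}\bigr)\to0 .
\]
So the total variation distance between $\Ball_{r_n}(\TT_{\lambda_n})$ and $\Ball_{r_n}(\TT_{\lambda_c})$ tends to zero.
\end{proof}

The hyperbolic Brownian plane differs in law from the Brownian plane \cite{B}. Theorems~\ref{te:main} and~\ref{te:uipt} thus identify $(n/g)^{1/4}$ as the scale at which the genus becomes visible from a typical point.

\begin{thebibliography}{99}

\bibitem{AS} O.~Angel and O.~Schramm. Uniform infinite planar triangulations. \emph{Comm. Math. Phys.} 241 (2003).

\bibitem{BM} J.~Bettinelli and G.~Miermont. Compact Brownian surfaces II. Orientable surfaces. arXiv:2212.12511.

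\bibitem{B} T.~Budzinski. The hyperbolic Brownian plane. \emph{Probab. Theory Related Fields} 171 (2018).

\bibitem{BCL} T.~Budzinski, G.~Chapuy and B.~Louf. Distances and isoperimetric inequalities in random triangulations of high genus. arXiv:2311.04005.

\bibitem{BL} T.~Budzinski and B.~Louf. Local limits of uniform triangulations in high genus. \emph{Invent. Math.} 223 (2021). arXiv:1902.00492.

\bibitem{CC} S.~R.~Carrell and G.~Chapuy. Simple recurrence formulas to count maps on orientable surfaces. \emph{J. Combin. Theory Ser. A} 133 (2015).

\bibitem{C} N.~Curien. Planar stochastic hyperbolic triangulations. \emph{Probab. Theory Related Fields} 165 (2016).

\bibitem{CLG1} N.~Curien and J.-F.~Le~Gall. The Brownian plane. \emph{J. Theoret. Probab.} 27 (2014).

\bibitem{CLG2} N.~Curien and J.-F.~Le~Gall. Scaling limits for the peeling process on random maps. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 53 (2017).

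\bibitem{FS} P.~Flajolet and R.~Sedgewick. \emph{Analytic Combinatorics}. Cambridge University Press, 2009.

\bibitem{G} Z.~Gao. The number of rooted triangular maps on a surface. \emph{J. Combin. Theory Ser. B} 52 (1991).

\bibitem{GJ} I.~P.~Goulden and D.~M.~Jackson. The KP hierarchy, branched covers, and triangulations. \emph{Adv. Math.} 219 (2008).

\bibitem{JL} S.~Janson and B.~Louf. Unicellular maps vs hyperbolic surfaces in large genus: simple closed curves. arXiv:2111.11903.

\bibitem{L1} T.~Lions. Local limits of uniform triangulations with boundaries in high genus. arXiv:2603.05491.

\bibitem{L2} T.~Lions. Typical distances in high-genus triangulations. arXiv:2606.27357.

\bibitem{S} B.~Stufler. Rerooting multi-type branching trees: the infinite spine case. arXiv:1908.04843.

\end{thebibliography}

\end{document}
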